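\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title[Singularities of the 3D chemotaxis-Navier-Stokes equations]{\bf Finite-time singularities of the 3D chemotaxis-Navier-Stokes equations with a slightly inhomogeneous consumption rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The experiments of Dombrowski et al. on aerobic bacteria show that chemotaxis and buoyancy can set a resting fluid into vigorous vortical motion. For the chemotaxis-Navier-Stokes equations, which model this effect, suitable weak solutions have been constructed and the size of their singular set has been estimated, but no solution has been shown to develop a singular point. We show that singular points do occur once the oxygen consumption rate may depend slightly on position. For any positive sensitivity and consumption rate, an arbitrarily small time-independent perturbation of the latter makes a uniform suspension at rest, under sufficiently strong gravity, develop an unbounded velocity in finite time. The solution is periodic in space, there is no source and no force other than gravity, and the concentrations of cells and oxygen stay smooth. The proof starts from the forced Navier-Stokes singularity recently constructed by OpenAI. The main difficulty is to replace its force by the buoyancy of a conserved cell density.
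\end{abstract}
\maketitle

\section{Introduction}

We study the model of Tuval et al. \cite{Tuval} for oxygen-consuming bacteria that swim in a viscous incompressible fluid:
\begin{equation}\label{eq:CNS}
\left\{
\begin{aligned}
&\partial_t n+u\cdot\nabla n-\Delta n=-\nabla\cdot(\chi(c)n\nabla c),\\
&\partial_t c+u\cdot\nabla c-\Delta c=-\kappa(x,c)n,\\
&\partial_t u+u\cdot\nabla u-\Delta u+\nabla P=-n\nabla\phi,\qquad \nabla\cdot u=0,
\end{aligned}
\right.
\end{equation}
for $x\in\R^3$ and $t>0$. The unknowns are the cell density $n$, the oxygen concentration $c$, the velocity $u$ and the pressure $P$. The sensitivity $\chi$, the consumption rate $\kappa$ and the gravitational potential $\phi$ are given and do not depend on time. In the usual form of the model $\kappa$ is a function of $c$ alone. Here we allow it a small dependence on $x$.

In the experiments of Dombrowski et al. \cite{Dom}, the bacteria gather into plumes which sink and drive jets and vortices. It is natural to ask whether a vortex created in this way can become singular. Following the approach of Caffarelli-Kohn-Nirenberg \cite{CKN}, Chen-Li-Wang \cite{CLW} bounded the size of the singular set at a first blow-up time. Chen-Li-Wang-Wang then constructed global suitable weak solutions \cite{CLWW1}, under assumptions which include $\kappa(c)=\Theta_0c\chi(c)$, and estimated the Hausdorff measure of their singular set \cite{CLWW2}. The half-space was treated by Chen-Yu \cite{CY}. These results limit the singular set from above, and leave open whether it can be nonempty.

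Let us recall what is known when $\kappa=\kappa(c)$. Firstly, for the full system, Duan-Lorz-Markowich \cite{DLM} obtained global classical solutions near constant states. Global weak solutions with large data were constructed, under structural conditions on $\chi$ and $\kappa$, by Chae-Kang-Lee \cite{CKL}, Winkler \cite{W16} and Kang-Lee-Winkler \cite{KLW}. In bounded convex domains Winkler \cite{W17} proved that such solutions eventually become smooth. Secondly, singularities have been excluded in several simpler situations. The two-dimensional system is globally well posed \cite{W12}. For $\chi=1$ and $\kappa=c$, Shi-Wang-Yang recently proved global regularity for the chemotaxis-Stokes system in $\R^3$ \cite{SWY1} and for the fluid-free system in every dimension \cite{SWY2}. Blow-up was proved by Li-Zhou \cite{LZ} for a different model, in which the cells produce the signal and their density collapses.

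What remains is the question in the title of \cite{W17}: ``How far do chemotaxis-driven forces influence regularity in the Navier-Stokes system?'' After the work of C\'ordoba and Mart\'inez-Zoroa on forced singularities and its continuation by Alp\"oge-Buckmaster (see \cite{AB}), OpenAI \cite{OA} constructed a solution of the Navier-Stokes equations which blows up under a smooth body force. Lei-Ren gave an exposition and a simplified proof \cite{LR1,LR2,LR3}, and Cao-Chi-Nie \cite{CCN} glued this solution into other forced flows. Its force is a time-dependent vector field, defined as the residual of the construction. Constantin-Ignatova-Vicol \cite{CIV} showed that it can neither vanish nor be analytic near the singular point. In \eqref{eq:CNS} there is no such force at our disposal. The buoyancy has a fixed direction, and its magnitude is one of the unknowns.

Our aim is to show that \eqref{eq:CNS} can nevertheless produce this singularity, starting from rest. Let $\T=\R/2\pi\mathbb Z$. We assume
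\begin{equation}\label{eq:coef}
\chi,\kappa_0\in C^\infty([0,\infty)),\qquad \kappa_0(0)=0,\qquad \chi>0,\ \kappa_0>0\ \text{ on }(0,\infty),
\end{equation}
and
\begin{equation}\label{eq:grav}
\nabla\phi=g\,\gamma(x_3)e_3,\qquad g>0,\qquad 0<\gamma\in C^\infty(\T).
\end{equation}
Uniform gravity is the case $\gamma\equiv1$. The initial state is
\begin{equation}\label{eq:data}
n(\cdot,0)=1,\qquad c(\cdot,0)=c_0,\qquad u(\cdot,0)=0,
\end{equation}
where $c_0>0$ is a constant. We consider solutions for which $n$, $c$, $u$ and $P+\phi$ are functions on $\T^3$. If $\kappa=\kappa_0$, the solution is $(1,\bar c(t),0)$, where
\[
\bar c\,'=-\kappa_0(\bar c),\qquad \bar c(0)=c_0 .
\]
We write $Q=\T^3\times[0,1]$.

\begin{definition}
A point $(x_*,1)$ is a singular point of a solution on $\T^3\times[0,1)$ if $u$ is unbounded in every neighbourhood of it.
\end{definition}

The main result of the paper is the following.

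\begin{theorem}\label{thm:main}
Assume \eqref{eq:coef} and \eqref{eq:grav}, and let $c_0>0$ and an integer $m\ge2$ be given. There are constants $g_0$ and $C$ with the following property. For every $g\ge g_0$ there is a consumption rate $\kappa\in C^m(\T^3\times[0,\infty))$, positive for $c>0$ and equal to $\kappa_0$ for $c$ outside a compact subinterval of $(0,c_0)$, such that
\[
\|\kappa-\kappa_0\|_{C^m}\le C/g,
\]
and the solution of \eqref{eq:CNS}, \eqref{eq:data} is smooth on $\T^3\times[0,1)$ and blows up at time $1$. More precisely:

(i) it has a singular point $(x_*,1)$, and $u$ extends smoothly to $Q\setminus\{(x_*,1)\}$;

(ii) $u\in L^\infty(0,1;L^2(\T^3))\cap L^2(0,1;H^1(\T^3))$;

(iii) $n$ and $c$ extend smoothly to $Q$, and $\|n-1\|_{C^m(Q)}+\|c-\bar c\|_{C^m(Q)}\le C/g$.

If $\gamma$ is not constant, then $\kappa$ can be taken in $C^\infty$.
\end{theorem}

\begin{remark}
(i) No relation between $\chi$ and $\kappa_0$ is assumed. The theorem applies to the prototype $\chi=1$, $\kappa_0=c$ of \cite{CLW,SWY1}, and to all smooth coefficients in the class of \cite{CLWW1} that are positive for $c>0$. To our knowledge it is the first blow-up result for a chemotaxis-fluid system with signal consumption and regular coefficients. By (iii), no condition on the regularity of $n$ and $c$ alone can rule out singular points of \eqref{eq:CNS}.

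(ii) Strong gravity can be exchanged for a dilute suspension. The system is invariant under
\[
(n,c,u,P)\mapsto(\lambda^2n,c,\lambda u,\lambda^2P)(\lambda x,\lambda^2t),\qquad \phi\mapsto\phi(\lambda x),\qquad \kappa\mapsto\kappa(\lambda x,c).
\]
Take $\gamma\equiv1$ and $\lambda=1/g$. Then for $\phi=x_3$ and every small constant $n_0>0$ there is a periodic $\kappa$ with $\|\kappa-\kappa_0\|_{C^m}\le C\sqrt{n_0}$ for which the solution with data $(n_0,c_0,0)$ blows up at time $1/n_0$.

(iii) The dependence of $\kappa$ on $x$ is essential to our proof. The oxygen level decreases in time at every point, so a function of $(x,c)$ can do the work of a control that depends on $(x,t)$. We do not decide whether blow-up occurs when $\kappa$ depends on $c$ alone; for constant $n$ and $c$ that problem contains the unforced Navier-Stokes equations. Nor do we treat the finite-mass data on $\R^3$ of \cite{CLWW1}.
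\end{remark}

The proof of Theorem \ref{thm:main} rests on a reduced system. Put $\eta=1/g$, $X(c)=\int_{c_0}^c\chi$ and
\begin{equation}\label{eq:ansatz}
n=1+\eta\theta,\qquad X(c)=X(\bar c(t))+\eta\psi,\qquad P=p-\phi .
\end{equation}
The first and third equations of \eqref{eq:CNS} become
\begin{equation}\label{eq:red}
\left\{
\begin{aligned}
&\partial_tu+u\cdot\nabla u-\Delta u+\nabla p+\gamma\theta e_3=0,\qquad\nabla\cdot u=0,\\
&\partial_t\theta+u\cdot\nabla\theta-\Delta\theta+\nabla\cdot\big((1+\eta\theta)\nabla\psi\big)=0 .
\end{aligned}
\right.
\end{equation}
This system is underdetermined. We construct a singular solution of it, and then read off $\kappa$ from the oxygen equation.

Let $z_*=(0,1)\in Q$ and $d=|x|+1-t$. A function is \emph{tempered} if it is smooth on $Q\setminus\{z_*\}$ and each of its derivatives is $O(d^{-N})$ for some $N$, which may depend on the derivative. A function is \emph{flat at $z_*$} (or \emph{flat at $t=1$}) if it is smooth on $Q$ and vanishes to infinite order at $z_*$ (or on $\{t=1\}$). The product of a tempered function and a function flat at $z_*$ is flat at $z_*$.

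We call $U$ an \emph{admissible flow} if it is tempered and, on $\T^3\times[0,1)$,
\begin{equation}\label{eq:U}
\partial_tU+U\cdot\nabla U-\Delta U+\nabla\Pi=f,\qquad\nabla\cdot U=0,
\end{equation}
where $U$ and $\Pi$ are supported in $\{|x|<1\}$ and $f$ is flat at $z_*$. The solution of \cite{OA} is an unbounded admissible flow; see Lemma \ref{lem:OA}. The next theorem transfers any admissible flow to \eqref{eq:red}. Its proof does not use \cite{OA}.

\begin{theorem}\label{thm:red}
Let $U$ be an admissible flow and $N\ge1$. Assume that either

(a) $\gamma'(0)\ne0$, \qquad or \qquad (b) $\gamma\equiv1$.

\noindent Then there is $\eta_0>0$ such that for $0<\eta\le\eta_0$ the system \eqref{eq:red} has a smooth solution on $\T^3\times[0,1)$, vanishing for $t\le\frac12$, with the following properties:

(i) $u-U$, $\theta$ and $\psi$ are bounded in $C^\infty(Q)$, uniformly in $\eta$;

(ii) $u-U$ and $\theta$ are flat at $z_*$;

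(iii) in case (a), $\nabla\psi$ is flat at $z_*$; in case (b), its derivatives of order at most $N$ vanish at $z_*$.
\end{theorem}

\begin{remark}
Property (iii) is the central point. The oxygen equation contains $u\cdot\nabla c$, so we need $\nabla\psi$ to vanish to high order where $u$ is singular. But $\psi$ solves an elliptic equation, and flat data in general give it a nonzero harmonic Taylor series at $z_*$. The pressure causes the same problem. In case (a) we remove these infinitely many obstructions by a construction in the style of Borel and Eidelheit \cite{Eid}. In case (b) we remove any finite number of them with small vortex rings placed far from the singular point.
\end{remark}

\begin{remark}
To turn a formal solution into an exact one we use ideas from control theory. Missing directions are generated through the nonlinearity, as in Agrachev-Sarychev \cite{AS} and Shirikyan \cite{Shi}. Control of low frequencies alternates with free decay of high ones, as in Lebeau-Robbiano \cite{LeRo}. For the control of regular flows through one component or through the temperature, see Coron-Lissy \cite{CL} and Nersesyan-Rissel \cite{NR}. Here the target is singular, and the correction must vanish to infinite order at the singular time.
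\end{remark}

We write $x=(x_h,x_3)$ and $v=(v_h,v_3)$, and $|x|$ is the distance to $0$ in $\T^3$. Spatial integrals and means are taken over $\T^3$. The Leray projection $\PP$ is the identity on constants. All constants are independent of $\eta$.

The paper is arranged as follows. In Section 2 we solve \eqref{eq:red} in formal power series at $t=1$. Section 3 contains a decomposition of divergence-free fields. It is used in Section 4 to reduce the error on one short time interval, and this step is iterated in Section 5. Theorems \ref{thm:red} and \ref{thm:main} are proved in Sections 6 and 7. The quoted results are collected in the Appendix.

\section{Formal solutions of the reduced system}

Let $\F$ be the closed subspace of $C^\infty(\T^3)$ of functions, or vector fields, that vanish to infinite order at $0$. Put $s=t-1$, and let $U_j$, $f_j$ be the coefficients of $s^j$ in the Taylor series of $U$, $f$ at $t=1$. Multiplication by $U_j$ is continuous on $\F$. Since $U$ is divergence free and supported in a ball, it has zero mean. By \eqref{eq:U}, each $f_j\in\F$ has zero mean too.

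Insert $u=U+\sum v_js^j$, $p=\Pi+\sum q_js^j$, $\theta=\sum\theta_js^j$ and $\psi=\sum\psi_js^j$ into \eqref{eq:red}. With $L\psi=\nabla\cdot((1+\eta\theta_0)\nabla\psi)$ we obtain, for $j\ge0$,
\begin{align}
(j+1)v_{j+1}+\nabla q_j+\gamma\theta_je_3&=G_j,\label{eq:F1}\\
(j+1)\theta_{j+1}+L\psi_j&=H_j,\label{eq:F2}
\end{align}
where
\begin{align*}
G_j&=\Delta v_j-f_j-\sum_{i=0}^j\nabla\cdot\big(U_i\otimes v_{j-i}+v_i\otimes U_{j-i}+v_i\otimes v_{j-i}\big),\\
H_j&=\Delta\theta_j-\sum_{i=0}^j\nabla\cdot\big((U_i+v_i)\theta_{j-i}\big)-\eta\sum_{i=1}^j\nabla\cdot(\theta_i\nabla\psi_{j-i}).
\end{align*}
A \emph{formal solution} is a sequence $v_j,q_j,\theta_j\in\F$, $\psi_j\in C^\infty(\T^3)$ which satisfies \eqref{eq:F1}, \eqref{eq:F2} and
\begin{equation}\label{eq:F3}
\nabla\cdot v_j=0,\qquad\int (v_j)_h=0,\qquad\int\theta_j=0 .
\end{equation}
Whenever the $v_i$ and $\theta_i$ belong to $\F$, the functions $G_j$ and $H_j$ belong to $\F$ and have zero mean.

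\begin{proposition}\label{prop:formal}
Under the assumptions of Theorem \ref{thm:red}, a formal solution exists for all small $\eta>0$, and each $v_j,q_j,\theta_j$ is bounded in $\F$ uniformly in $\eta$. In case (a), every $\psi_j$ belongs to $\F$. In case (b), every $v_j$ has zero mean, and $\nabla\psi_j=O(|x|^{N+1})$ for $j\le N$.
\end{proposition}

Let $\Gamma$ be the even Green function with $\Delta\Gamma=\delta_0-(2\pi)^{-3}$. Let $\HH_\ell$ be the space of harmonic polynomials that are homogeneous of degree $\ell\ge1$. For $Y\in\HH_\ell$ put $Z_Y=Y(\partial)\Gamma$. This function is harmonic on $\T^3\setminus\{0\}$. Near $0$ it differs by a smooth function from
\[
Z_Y^0=Y(\partial)\frac{-1}{4\pi|x|}=c_\ell\,Y(x)|x|^{-2\ell-1},\qquad c_\ell\ne0 .
\]
If $\partial_3^2Z_Y^0=0$, then $Z_Y^0$ is affine on every vertical line that misses $0$, and it tends to zero along the line. Hence
\begin{equation}\label{eq:inj}
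\partial_3^2Z^0_Y=0\quad\Longrightarrow\quad Y=0 .
\end{equation}

\begin{lemma}\label{lem:moment}
Let $q\in C^\infty(\T^3)$ and $\Delta q\in\F$. The term of degree $\ell\ge1$ in the Taylor series of $q$ at $0$ vanishes if and only if $\int Z_Y\Delta q=0$ for all $Y\in\HH_\ell$.
\end{lemma}

{\bf Proof.} This term belongs to $\HH_\ell$, because $\Delta q\in\F$. The pairing $(Y,Y')\mapsto Y(\partial)Y'$ is an inner product on $\HH_\ell$, so the term vanishes exactly when $Y(\partial)q(0)=0$ for all $Y\in\HH_\ell$. As $Y(\partial)q$ has zero mean,
\[
Y(\partial)q(0)=\int\Gamma\,Y(\partial)\Delta q=(-1)^\ell\int Z_Y\Delta q .
\]
The integration by parts is justified since $\Delta q\in\F$. \qed

\begin{lemma}\label{lem:flat}
Let $\gamma'(0)\ne0$, fix $\theta_0\in\F$, and let $0\le\eta\le1$. For every $h\in\F$ with zero mean there are $q,\psi\in\F$ such that
\begin{equation}\label{eq:flat}
\Delta q-\partial_3(\gamma L\psi)=h .
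\end{equation}
If $h$ ranges over a bounded set of $\F$, then $q$ and $\psi$ can be chosen in a bounded set independent of $\eta$.
\end{lemma}

{\bf Proof.} For any $\psi\in\F$, equation \eqref{eq:flat} has a unique smooth solution $q$ with $q(0)=0$. By Lemma \ref{lem:moment}, $q\in\F$ if and only if
\begin{equation}\label{eq:mom}
\int\psi\,T_Y=\int hZ_Y\qquad\text{for all }Y\in\HH_\ell,\ \ell\ge1,
\end{equation}
where, away from $0$,
\[
T_Y=L(\gamma\partial_3Z_Y)=2\gamma'\partial_3^2Z_Y+\gamma''\partial_3Z_Y+\eta\nabla\cdot\big(\theta_0\nabla(\gamma\partial_3Z_Y)\big).
\]
The last term is bounded. Thus, for $Y\in\HH_\ell$,
\begin{equation}\label{eq:lim}
r^{\ell+3}T_Y(ry)\longrightarrow2\gamma'(0)\,\partial_3^2Z^0_Y(y)\qquad\text{as }r\to0,
\end{equation}
uniformly in $\eta$ and in $1\le|y|\le2$.

Fix $\ell$, and take a basis $(Y_i)$ of $\HH_1\oplus\dots\oplus\HH_\ell$ with $Y_i\in\HH_{\ell_i}$. By \eqref{eq:inj} and homogeneity, the corresponding limits in \eqref{eq:lim} are linearly independent on $\{1<|y|<2\}$. Choose test functions $\omega_i$ on this annulus that are dual to them. For
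\[
\psi^\ell(x)=r^\ell\sum_i\alpha_i\,\omega_i(x/r)
\]
we then have $\int\psi^\ell T_{Y_i}=r^{\ell-\ell_i}(M_r\alpha)_i$, where the matrix $M_r$ tends to the identity as $r\to0$. So for any linear form $\Lambda$ on $\HH_\ell$ and all small $r$ we can choose $\alpha$ such that
\[
\int\psi^\ell T_Y=\begin{cases}\Lambda(Y),&Y\in\HH_\ell,\\0,&Y\in\HH_{\ell'},\ \ell'<\ell,\end{cases}
\qquad\|\psi^\ell\|_{C^{\ell-1}}\le C_\ell\,r\,|\Lambda| .
\]

We do this for $\ell=1,2,\dots$ in turn, with
\[
\Lambda(Y)=\int hZ_Y-\sum_{\ell'<\ell}\int\psi^{\ell'}T_Y,
\]
and with $r=r_\ell$ so small that $\|\psi^\ell\|_{C^{\ell-1}}\le2^{-\ell}$. Each $\psi^\ell$ vanishes near $0$, so $\psi=\sum\psi^\ell$ converges in $\F$. It satisfies \eqref{eq:mom}, because $\psi\mapsto\int\psi T_Y$ is continuous on $\F$. If $h$ lies in a bounded set, induction on $\ell$ shows that $\Lambda$ is bounded and that $r_\ell$ can be chosen independently of $h$ and $\eta$. This gives the last assertion. \qed

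\medskip
{\bf Proof of Proposition \ref{prop:formal}.} Case (a) is treated in Step I, and case (b) in Steps II--IV.

{\bf Step I. Non-uniform gravity.} Take $v_0=0$. Lemma \ref{lem:flat}, with $\Delta$ in place of $L$, gives $q_0,\psi_{-1}\in\F$ such that $\theta_0=-\Delta\psi_{-1}$ satisfies
\[
\Delta q_0+\partial_3(\gamma\theta_0)=\nabla\cdot G_0 .
\]
Note that $\theta_0$ does not depend on $\eta$. Equation \eqref{eq:F1} now defines a divergence-free $v_1\in\F$.

Suppose that $v_i$ for $i\le j+1$, $\theta_i$ for $i\le j$, and $\psi_i$ for $i<j$ are known. They determine $G_{j+1}$ and $H_j$. By Lemma \ref{lem:flat} there are $q_{j+1},\psi_j\in\F$ with
\[
(j+1)\Delta q_{j+1}-\partial_3(\gamma L\psi_j)=(j+1)\nabla\cdot G_{j+1}-\partial_3(\gamma H_j).
\]
Define $\theta_{j+1}$ by \eqref{eq:F2}, and then $v_{j+2}$ by \eqref{eq:F1}. The displayed equation says that $\nabla\cdot v_{j+2}=0$. The mean conditions in \eqref{eq:F3} follow by integrating \eqref{eq:F1} and \eqref{eq:F2}. The uniform bounds follow from those in Lemma \ref{lem:flat}.

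{\bf Step II. A solution of \eqref{eq:F1} in a slab.} From now on $\gamma\equiv1$. Let $\Sigma=\{|x_3|\le2\}$, and let $G\in\F$ be a vector field with zero mean and support in $\Sigma$. Put $I_+=(0,2)$ and $I_-=(-2,0)$, and fix $\rho_\pm\in C_c^\infty(I_\pm)$ with integral one. Let $q_\pm$ be the mean-zero solutions on $\T^2$ of
\[
\Delta_hq_\pm=\int_{I_\pm}\nabla_h\cdot G_h\,dx_3 .
\]
Define $q=q_+\rho_++q_-\rho_-$ and
\[
v_h=G_h-\nabla_hq,\qquad v_3=-\int_0^{x_3}\nabla_h\cdot v_h\,dx_3',\qquad\theta=G_3-v_3-\partial_3q .
\]
These functions belong to $\F$, and by the choice of $q_\pm$ they are supported in $\Sigma$. They satisfy $v+\nabla q+\theta e_3=G$ and $\nabla\cdot v=0$, and $v$ and $\theta$ have zero mean. Starting from $v_0=0$ and applying this to $G_0,G_1,\dots$, we obtain a solution of \eqref{eq:F1} and \eqref{eq:F3} that is supported in $\Sigma$ and independent of $\eta$.

{\bf Step III. Vortex rings.} Let $a\not\equiv0$ be a smooth radial function with compact support in the unit ball, and let
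\[
W=\nabla\partial_3a-(\Delta a)e_3 .
\]
This field is divergence free and axisymmetric without swirl, and $W_3=-\Delta_ha\not\equiv0$. The horizontal part of $W\cdot\nabla W$ is radial in each horizontal plane. It therefore equals $\nabla_h\Xi$ for a smooth axisymmetric $\Xi$ supported in the ball. Put
\[
\vartheta_1=\Delta a,\qquad\vartheta_2=-\Delta^2a,\qquad\vartheta_3=\partial_3\Xi-W\cdot\nabla W_3 .
\]
These functions and $W$ have zero mean, and
\begin{equation}\label{eq:ring}
W+\vartheta_1e_3=\nabla\partial_3a,\quad-\Delta W+\vartheta_2e_3=-\nabla\partial_3\Delta a,\quad W\cdot\nabla W+\vartheta_3e_3=\nabla\Xi .
\end{equation}
Hence, for any function $\beta(s)$, the pair
\[
u=\beta W,\qquad\theta=\beta'\vartheta_1+\beta\vartheta_2+\beta^2\vartheta_3
\]
solves the first equation of \eqref{eq:red}, with a pressure supported in the ball. If $Z$ is harmonic in the ball, then
\begin{equation}\label{eq:ringmom}
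\int Z\,(\partial_t\theta+u\cdot\nabla\theta-\Delta\theta)=\beta\beta'A(Z)+\beta^2A'(Z)+\beta^3A''(Z),
\end{equation}
where $A$, $A'$, $A''$ are linear forms and
\[
A(Z)=2\int Z\vartheta_3-\int\vartheta_1W\cdot\nabla Z .
\]

We have $A(1)=0$, and $A(x_1)=A(x_2)=0$ by symmetry. Test the first identity in \eqref{eq:ring} with $W$, and the third with the divergence-free field $(-x_1/2,-x_2/2,x_3)$. This gives
\[
-\int\vartheta_1W_3=\int|W|^2,\qquad\int x_3\vartheta_3=\int\Big(W_3^2-\frac12|W_h|^2\Big),
\]
so $A(x_3)=3\|W_3\|_{L^2}^2$. If $a$ is replaced by $r^2a((x-y)/r)$, the form $A$ becomes $A_{y,r}(Z)=r^2A(Z(y+r\,\cdot))$. Thus
\begin{equation}\label{eq:dipole}
r^{-3}A_{y,r}(Z)\longrightarrow3\|W_3\|_{L^2}^2\,\partial_3Z(y)\qquad\text{as }r\to0 .
\end{equation}

{\bf Step IV. Cancellation of the Taylor coefficients of $\psi$.} Let $\HH=\HH_1\oplus\dots\oplus\HH_{N+1}$, and extend $Y\mapsto Z_Y$ linearly. Suppose that $\partial_3Z_Y=0$ outside $\Sigma$. By analyticity it vanishes on $\T^3\setminus\{0\}$. Applying \eqref{eq:inj} to the most singular part at $0$, we find $Y=0$. So the forms $Y\mapsto\partial_3Z_Y(y)$, $y\notin\Sigma$, span $\HH^*$. By \eqref{eq:dipole} we can place $\dim\HH$ rings in disjoint small balls outside $\Sigma$, so that their forms $Y\mapsto A_i(Z_Y)$ are a basis of $\HH^*$.

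Give the $i$-th ring the amplitude
\[
\beta_i(s)=1+\sum_{j=1}^{N+1}\beta_{ij}s^j ,
\]
and add the Taylor coefficients of all the rings to the solution of Step II. The supports are disjoint, so \eqref{eq:F1} and \eqref{eq:F3} still hold. For $\beta=(\beta_{ij})$ in a bounded set and $|\eta|$ small, $L$ is uniformly elliptic. Then \eqref{eq:F2} determines mean-zero functions $\psi_0,\psi_1,\dots$, which depend smoothly on $(\beta,\eta)$ and satisfy $\Delta\psi_j\in\F$. By Lemma \ref{lem:moment} it remains to solve
\begin{equation}\label{eq:Phi}
\Phi_j(\beta,\eta)=0\quad(0\le j\le N),\qquad\text{where}\quad\Phi_j(\beta,\eta):\ Y\in\HH\mapsto-\int Z_Y\Delta\psi_j .
\end{equation}

For $\eta=0$, the function $-\Delta\psi_j$ is the coefficient of $s^j$ in $\partial_t\theta+u\cdot\nabla\theta-\Delta\theta$. By \eqref{eq:ringmom},
\[
\Phi_j(\beta,0)=(j+1)\sum_i\beta_{i,j+1}A_i+\big(\text{a polynomial in the }\beta_{ij'}\text{ with }j'\le j\big).
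\]
This triangular system has a zero, at which its Jacobian is invertible. The implicit function theorem gives a bounded family of solutions $\beta(\eta)$ of \eqref{eq:Phi} for small $\eta$. \qed

\section{Decomposition of divergence-free fields}

Let $\V$ be the space of smooth divergence-free fields $y$ on $\T^3$ with $\int y_h=0$, and put
\[
B(a,b)=\tfrac12\PP(a\cdot\nabla b+b\cdot\nabla a).
\]
A vertical force $he_3$ acts on the fluid through $\PP(he_3)$. The next lemma shows that such fields and their interactions generate $\V$.

\begin{lemma}\label{lem:span}
There are an integer $m_0$ and fields $a_i=\PP(\tilde h_ie_3)$, $1\le i\le16$, where the $\tilde h_i$ are smooth with zero mean and $B(a_i,a_i)=0$, such that every $y\in\V$ can be written as
\[
y=-b_0+2\sum_{i=1}^{16}B(a_i,b_i),\qquad b_i=\PP(h_ie_3),\qquad\|h_i\|_{H^m}\le C_m\|y\|_{H^{m+m_0}}
\]
for all $m\ge0$. The functions $h_1,\dots,h_{16}$ have zero mean, and so does $h_0$ if $y$ has zero mean.
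\end{lemma}

{\bf Proof.} For $k\in\mathbb Z^3$ let
\[
E_k=(k_3k_h,-|k_h|^2)e^{ik\cdot x}=-|k|^2\,\PP(e^{ik\cdot x}e_3).
\]
We use the eight frequencies $l$ with $l_h\in\{\pm e_1,\pm e_2\}$ and $l_3\in\{0,1\}$. If $k=l+l'$, the horizontal part of $E_l\cdot\nabla E_{l'}+E_{l'}\cdot\nabla E_l$ is
\begin{equation}\label{eq:inter}
i\Big(l_3l_3'(l_h\cdot l_h')\,k_h-(l_3')^2\,l_h'-|l_h'|^2l_3^2\,l_h\Big)e^{ik\cdot x}.
\end{equation}

Let $k_h\ne0$. The divergence-free modes of frequency $k$ are spanned by the orthogonal fields $E_k$ and $(k_h^\perp,0)e^{ik\cdot x}$. By \eqref{eq:inter}, the scalar product of $2B(E_l,E_{l'})$ with $(k_h^\perp,0)$ is $iDe^{ik\cdot x}$, where
\[
D=(l_h\cdot k_h^\perp)\big((l_3')^2-|l_h'|^2l_3^2\big)\in\mathbb Z .
\]
Choose $l_h$ not parallel to $k_h$ and with $l_h\cdot k_h\le0$, so that $|l_h'|^2\ge2$. Take $l_3=0$ if $k_3\ne0$, and $l_3=1$ if $k_3=0$. In both cases $|D|\ge1$.

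If $k_h=0$ and $k_3\ne0$, the choices $l=e_1,e_2$ give $2B(E_l,E_{l'})=ik_3^2\,l\,e^{ik\cdot x}$. These span the divergence-free modes of frequency $k$. The zero mode of $y$ is a multiple of $e_3=\PP e_3$.

Thus every nonzero mode $\hat y(k)e^{ik\cdot x}$ is a combination of $E_k$ and the $B(E_l,E_{k-l})$, with coefficients bounded by a fixed power of $|k|$ times $C|\hat y(k)|$. Sum over $k$ and take real parts. The $a_i$ are the real and imaginary parts of the eight $E_l$. They are shear flows, so $B(a_i,a_i)=0$. \qed

\section{Uniform estimates for the controlled system}

In this section and the next we prove the following result. It corrects an approximate solution, and also connects it to the state of rest.

\begin{proposition}\label{prop:exact}
Let $\bar u$ be smooth on $\T^3\times[0,1)$ with values in $\V$, and let each of its derivatives be bounded by a power of $(1-t)^{-1}$, up to a constant. Let $\bar h\in C^\infty(Q)$, and suppose that
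\[
F_0=\partial_t\bar u-\Delta\bar u+B(\bar u,\bar u)-\PP(\bar he_3)
\]
is flat at $t=1$. Then there are $u$ and $h$, vanishing for $t\le\frac12$, such that
\begin{equation}\label{eq:exact}
\partial_tu-\Delta u+B(u,u)=\PP(he_3),\qquad\nabla\cdot u=0,
\end{equation}
and $u-\bar u$ and $h-\bar h$ are flat at $t=1$. Their bounds in $C^\infty(Q)$ depend only on the bounds for $\bar u$, $\bar h$ and $F_0$. If $\bar u$ and $\bar h$ have zero mean at all times, so does $h$.
\end{proposition}

We write $\|\cdot\|$ for the norm of $H^2(\T^3)$. The time $t_0\in(\frac12,1)$ will be chosen close to $1$. Let $\zeta(t)\in[0,1]$ be smooth, equal to $0$ for $t\le t_0$ and to $1$ near $t=1$. We set $u=0$ and $h=0$ for $t\le t_0$. For $t\ge t_0$ we look for
\[
u=\bar u+w,\qquad h=\zeta\bar h+h^* .
\]
With $\A(t)=-\Delta+2B(\bar u(t),\cdot)$ and $F=F_0+(1-\zeta)\PP(\bar he_3)$, equation \eqref{eq:exact} becomes
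\begin{equation}\label{eq:w}
\partial_tw+\A w+B(w,w)=\PP(h^*e_3)-F,\qquad w(t_0)=-\bar u(t_0).
\end{equation}
The norm $\|F\|$ is bounded independently of $t_0$. For smooth $h^*$, the solution remains smooth and in $\V$ as long as $\|w\|$ is bounded.

Fix $\alpha\ge1$ such that $\|\bar u(t)\|\le C(1-t)^{1-\alpha}$, and define
\[
\tau_j=1-t_j,\qquad R_j=\tau_j^{-\alpha},\qquad t_{j+1}=t_j+R_j^{-4}.
\]
Then $t_j\uparrow1$. If $\tau_0$ is small, then $\tau_{j+1}\ge\tau_j/2$, $R_j\ge4$ and
\begin{equation}\label{eq:R}
\|\bar u\|\le R_j/2,\qquad\|F\|\le R_j/2\qquad\text{on }[t_j,t_{j+1}].
\end{equation}

Since $F_0$ is flat, there is a function $\nu(\tau)\to\infty$ as $\tau\to0$, which is $1$-Lipschitz in the variable $\log(1/\tau)$, such that $\|F_0(t)\|\le\tau^{\nu(\tau)^2}$ whenever $1-t\le\tau$ and $\tau$ is small. Put $\delta_j=\tau_j^{\nu(\tau_j)}$. For every $N$,
\begin{equation}\label{eq:delta}
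\delta_j=O(\tau_j^N),\qquad\sup_{t\ge t_j}\|F_0(t)\|=O(\delta_j^N),\qquad\delta_{j+1}/\delta_j\to1 .
\end{equation}
The last property holds because $|\log(\delta_{j+1}/\delta_j)|\le C\tau_j^3\log(1/\tau_j)$.

\begin{lemma}\label{lem:step}
For every integer $M\ge1$ there is $\tau(M)>0$, independent of $t_0$, with the following property. Let $\tau_j\le\tau(M)$, $w(t_j)\in\V$ and
\[
\eps_j:=\|w(t_j)\|+\sup_{[t_j,t_{j+1}]}\|F\|\le R_j .
\]
Then there is $h^*\in C_c^\infty(\T^3\times(t_j,t_{j+1}))$ for which $w$ exists on $[t_j,t_{j+1}]$ and
\begin{gather}
\|w(t_{j+1})\|\le\tfrac14\eps_j+\delta_j^M,\label{eq:contr}\\
\sup_{[t_j,t_{j+1}]}\|w\|\le\delta_j^{-1}\sqrt{\eps_j},\qquad\|h^*\|_{C^i}\le\delta_j^{-i-2}\sqrt{\eps_j}\quad(0\le i\le M).\label{eq:cost}
\end{gather}
\end{lemma}

{\bf Proof.} We drop the index $j$ from $\tau,R,\delta,\eps$, and may assume $\eps>0$. We write $a\preceq b$ if $a\le C\tau^{-C}b$, where $C$ may depend on $M$. For example, $\eps\preceq1$. By \eqref{eq:delta}, any such factor $C\tau^{-C}$ is less than $\delta^{-1/100}$ when $\tau$ is small. Let $t'=t_{j+1}-\delta$, so that $t'-t_j\ge R^{-4}/2$.

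{\bf Step I. Free decay.} Take $h^*=0$ on $[t_j,t']$. Since $H^2$ is an algebra, $\|e^{t\Delta}B(a,b)\|\le Ct^{-1/2}\|a\|\|b\|$ for divergence-free $a$ and $b$. As long as $\|w\|\le2\eps$, Duhamel's formula and \eqref{eq:R} give
\[
\|w(t)-e^{(t-t_j)\Delta}w(t_j)\|\le CR^{-2}R\,\eps+R^{-4}\eps\le CR^{-1}\eps .
\]
Hence $\|w\|\le2\eps$ on $[t_j,t']$. Let $y$ be the part of $w(t')$ with frequencies $|k|\le R^3$. On the other frequencies the heat semigroup gains the factor $\exp(-R^2/2)$. So, for each fixed $m$,
\begin{equation}\label{eq:high}
\|w(t')-y\|\le CR^{-1}\eps,\qquad\|y\|_{H^m}\preceq\eps .
\end{equation}

{\bf Step II. The control.} Decompose $y$ by Lemma \ref{lem:span}. Put $\lambda=\delta^{-1/10}$ and
\[
\xi_i=\lambda\sqrt\eps\,a_i+\frac{b_i}{\lambda\sqrt\eps},\qquad1\le i\le16 .
\]
Then $\|\xi_i\|_{H^m}\preceq\lambda\sqrt\eps$. Since $B(a_i,a_i)=0$,
\begin{equation}\label{eq:stress}
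\Big\|y+b_0-\sum_iB(\xi_i,\xi_i)\Big\|=\frac1{\lambda^2\eps}\Big\|\sum_iB(b_i,b_i)\Big\|\preceq\lambda^{-2}\eps .
\end{equation}
Fix $\rho_0,\dots,\rho_{16}\in C_c^\infty(0,1)$ such that $\rho_0$ has integral one, while $\rho_1,\dots,\rho_{16}$ are orthonormal in $L^2(0,1)$ and orthogonal to all polynomials of degree less than $M$. With $\sigma=(t-t')/\delta$, let
\[
z=\delta^{-1/2}\sum_i\rho_i(\sigma)\xi_i,\qquad\PP(h^*e_3)=\partial_tz+\delta^{-1}\rho_0(\sigma)b_0 .
\]
Here $h^*$ is the corresponding combination of the functions $\tilde h_i$ and $h_i$ of Lemma \ref{lem:span}. We have $\|h^*\|_{C^i}\preceq\delta^{-i-3/2}\lambda\sqrt\eps$ for $i\le M$, which gives the second bound in \eqref{eq:cost}.

{\bf Step III. The linear response.} Let $S(t_2,t_1)$ be the evolution operator of $\partial_t+\A$ on divergence-free fields, for $t'\le t_1\le t_2\le t_{j+1}$. For divergence-free $a$ and $v$,
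\begin{equation}\label{eq:comm}
|\langle B(a,v),v\rangle_{H^m}|\le C\|a\|_{H^{m+1}}\|v\|_{H^m}^2,\qquad m=2,3.
\end{equation}
As $\delta\|\bar u\|_{H^4}\preceq\delta$, the norm of $S$ on $H^2$ and on $H^3$ is at most $2$.

Let $z^*$ solve $\partial_tz^*+\A z^*=\partial_tz$ with $z^*(t')=0$. Then
\begin{equation}\label{eq:zstar}
z^*(t)-z(t)=-\int_{t'}^tS(t,t_1)\A(t_1)z(t_1)\,dt_1,\qquad\|z^*-z\|_{H^3}\preceq\delta^{1/2}\lambda\sqrt\eps .
\end{equation}
Since $z(t_{j+1})=0$, we get
\[
z^*(t_{j+1})=-\delta^{1/2}\sum_i\int_0^1\rho_i(\sigma)K_i(t'+\delta\sigma)\,d\sigma,\qquad K_i(t)=S(t_{j+1},t)\A(t)\xi_i .
\]
Now $\partial_tS(t_{j+1},t)=S(t_{j+1},t)\A(t)$. Hence $\partial_t^MK_i$ is obtained by applying $S$ to a sum of products of at most $M+1$ factors $\partial_t^{i'}\A$ acting on $\xi_i$. It follows that
\[
\|\partial_t^MK_i\|\preceq\|\xi_i\|_{H^{2M+4}}\preceq\lambda .
\]
Taylor's formula and the vanishing moments of $\rho_i$ give $\|z^*(t_{j+1})\|\preceq\delta^{M+1/2}\lambda$, and therefore
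\begin{equation}\label{eq:zend}
\|z^*(t_{j+1})\|\le\delta^M .
\end{equation}

{\bf Step IV. The remainder.} Let
\[
y^*(t)=y+\int_{t'}^t\big(\delta^{-1}\rho_0b_0-B(z,z)\big)\,dt_1 .
\]
By orthonormality, the integral of $B(z,z)$ over $[t',t_{j+1}]$ is $\sum_iB(\xi_i,\xi_i)$. With \eqref{eq:stress} we obtain
\begin{equation}\label{eq:yend}
\|y^*\|_{H^4}\preceq\lambda^2\eps,\qquad\|y^*(t_{j+1})\|\le\eps/8 .
\end{equation}
Put $r=w-z^*-y^*$ and $z'=z^*-z+y^*$. By \eqref{eq:w},
\[
\partial_tr-\Delta r+2B(\bar u+z+z',r)+B(r,r)=\mathcal E,
\]
where
\[
\mathcal E=-F-\A y^*-2B(z,z')-B(z',z').
\]
We have $\|z\|_{H^3}\preceq\delta^{-1/2}\lambda\sqrt\eps$. By \eqref{eq:zstar} and \eqref{eq:yend}, $\|z'\|_{H^3}\preceq\lambda^2\sqrt\eps$. Hence
\[
\|\mathcal E\|\preceq\delta^{-1/2}\lambda^3\eps=\delta^{-4/5}\eps,\qquad\|\bar u+z+z'\|_{H^3}\preceq\delta^{-3/5}.
\]
Using \eqref{eq:comm} and $|\langle B(r,r),r\rangle_{H^2}|\le C\|r\|^2\|\nabla r\|$, the energy estimate in $H^2$ yields
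\[
\frac d{dt}\|r\|\le C\big(\|\bar u+z+z'\|_{H^3}+\|r\|^2\big)\|r\|+\|\mathcal E\| .
\]
The interval $[t',t_{j+1}]$ has length $\delta$, and $\|r(t')\|\le CR^{-1}\eps$ by \eqref{eq:high}. As long as $\|r\|\le\eps$, Gronwall's inequality gives, for small $\tau$,
\[
\|r\|\le2\big(CR^{-1}+\delta^{1/10}\big)\eps\le\eps/8 .
\]
So this bound holds on the whole interval. Together with \eqref{eq:zend} and \eqref{eq:yend} it proves \eqref{eq:contr}. Finally, $\|w\|\preceq\delta^{-3/5}\sqrt\eps$ on $[t_j,t_{j+1}]$, which gives the first bound in \eqref{eq:cost}. \qed

\section{The convergence of the iteration}

{\bf Proof of Proposition \ref{prop:exact}.} Choose $t_0$ such that \eqref{eq:R} holds and $\tau_0\le\tau(1)$. Then choose integers $M_j\to\infty$ with $\tau_j\le\tau(M_j)$. We apply Lemma \ref{lem:step} on $[t_j,t_{j+1}]$ with $M=M_j$. This is possible for every $j$. Indeed, $\|w(t_0)\|\le R_0/2$. If $\|w(t_j)\|\le R_j/2$, then $\eps_j\le R_j$ and
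\[
\|w(t_{j+1})\|\le R_j/4+1\le R_{j+1}/2 .
\]
The control $h^*$ vanishes near each $t_j$. So $h$ is smooth for $t<1$, and $u$ is a smooth solution of \eqref{eq:exact} on $\T^3\times[0,1)$.

Fix $N$. For large $j$ we have $F=F_0$ on $[t_j,1)$, and \eqref{eq:contr} and \eqref{eq:delta} give
\[
\eps_{j+1}\delta_{j+1}^{-N}\le\tfrac12\,\eps_j\delta_j^{-N}+1 .
\]
Thus $\eps_j=O(\delta_j^N)$ for every $N$. By \eqref{eq:cost}, the norm $\|w(t)\|$ and every derivative of $h^*$ decay faster than any power of $1-t$. In particular $h-\bar h$ is flat at $t=1$.

For $m\ge2$ and $\tau=1-t$ small, Duhamel's formula on $[t-\tau,t]$ gives
\begin{align*}
\|w(t)\|_{H^{m+1/2}}\le{}&C\tau^{-1/4}\|w(t-\tau)\|_{H^m}\\
&+C\sup_{[t-\tau,t]}\Big(\big(\|\bar u\|_{H^m}+\|w\|_{H^m}\big)\|w\|_{H^m}+\|h^*\|_{H^m}+\|F\|_{H^m}\Big).
\end{align*}
By induction, all Sobolev norms of $w$ decay faster than any power of $1-t$. By \eqref{eq:w} so do those of its time derivatives. Hence $u-\bar u$ is flat at $t=1$.

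The numbers $t_j,\delta_j,M_j$ and the constants above depend only on the bounds for $\bar u$, $\bar h$ and $F_0$. On each fixed interval $[t_j,t_{j+1}]$, the formula for $h^*$ bounds all its derivatives in terms of the same data. The $H^2$ bound for $w$ then controls all derivatives of $u$ there. This proves the assertion about bounds.

Finally, let $\bar u$ and $\bar h$ have zero mean. If $w(t_j)$ has zero mean, so does the field $y$ in Lemma \ref{lem:step}. By Lemma \ref{lem:span} so does $h^*$, and hence $w(t_{j+1})$. By induction $h$ has zero mean. \qed

\section{Proof of Theorem \ref{thm:red}}

{\bf Step I. The approximate solution.} Take the formal solution of Proposition \ref{prop:formal}. By Lemma \ref{lem:Borel} there are $\bar v,\bar q,\bar\theta$, uniformly bounded in $C^\infty(Q)$, with Taylor coefficients $v_j,q_j,\theta_j$ at $t=1$. They are flat at $z_*$, and satisfy \eqref{eq:F3} at all times. Put $\bar u=U+\bar v$. The residual
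\begin{align*}
&\partial_t\bar u+\bar u\cdot\nabla\bar u-\Delta\bar u+\nabla(\Pi+\bar q)+\gamma\bar\theta e_3\\
&\qquad=f+\partial_t\bar v-\Delta\bar v+\nabla\cdot(U\otimes\bar v+\bar v\otimes U+\bar v\otimes\bar v)+\nabla\bar q+\gamma\bar\theta e_3
\end{align*}
is uniformly bounded in $C^\infty(Q)$, because $U$ is tempered. By \eqref{eq:F1} it is flat at $t=1$. So Proposition \ref{prop:exact} applies with $\bar h=-\gamma\bar\theta$, uniformly in $\eta$. Let $u$ and $h$ be the functions it provides.

{\bf Step II. The density.} In case (b) put $\theta=-h$, which has zero mean. In case (a) the function $1/\gamma$ is not constant, so there is a smooth $\omega(x_3)$ with $\int\omega=0$ and $\int\omega/\gamma=1$. Then $\PP(\omega e_3)=0$, and we put
\[
\theta=\frac{-h+h_0(t)\,\omega}\gamma,\qquad h_0(t)=\int\frac h\gamma=\int\frac{h-\bar h}\gamma .
\]
In both cases $\theta$ has zero mean and vanishes for $t\le\frac12$, and $\theta-\bar\theta$ is flat at $t=1$. Moreover $\PP(\gamma\theta e_3)=-\PP(he_3)$. Hence the first equation of \eqref{eq:red} holds with a periodic pressure, and $u-U$ and $\theta$ have properties (i) and (ii).

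{\bf Step III. The signal.} Decrease $\eta_0$ so that $1+\eta\theta\ge\frac12$. For each $t$, let $\psi$ be the mean-zero solution of
\[
\nabla\cdot\big((1+\eta\theta)\nabla\psi\big)=\Delta\theta-\partial_t\theta-\nabla\cdot(u\theta).
\]
The right-hand side has zero mean. It is uniformly bounded in $C^\infty(Q)$, since $u$ is tempered and $\theta$ is flat at $z_*$. By elliptic regularity $\psi$ is uniformly bounded in $C^\infty(Q)$, and it vanishes for $t\le\frac12$.

The Taylor coefficients of $u-U$ and $\theta$ at $t=1$ are $v_j$ and $\theta_j$. So the Taylor coefficients of $\psi$ solve \eqref{eq:F2}. The kernel of $L$ consists of the constants, and by induction these coefficients differ from the $\psi_j$ by constants. Property (iii) now follows from Proposition \ref{prop:formal}. \qed

\section{Proof of Theorem \ref{thm:main}}

{\bf Proof.} If $\gamma$ is not constant, a vertical translation gives $\gamma'(0)\ne0$. If it is constant, we absorb it into $g$. Let $U$ be the unbounded admissible flow of Lemma \ref{lem:OA}. Choose $N_0$ so that the derivatives of $U$ of order at most $m$ are $O(d^{-N_0})$, and apply Theorem \ref{thm:red} with $N=N_0+m$ and $\eta=1/g$. The derivatives of $U\cdot\nabla\psi$ of order at most $m$ are then $O(d)$. Hence
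\begin{equation}\label{eq:transport}
u\cdot\nabla\psi\ \text{ is bounded in }C^m(Q),\text{ uniformly in }\eta .
\end{equation}
In case (a) this function belongs to $C^\infty(Q)$.

By Lemma \ref{lem:Seeley} we extend $\psi$ to $\T^3\times[0,2]$, so that it vanishes for $t\ge\frac32$. By \eqref{eq:coef}, $\bar c>0$ and $\bar c\,'<0$ on $[0,2]$, and $X$ is a diffeomorphism from $(0,\infty)$ onto an open interval. For small $\eta$, \eqref{eq:ansatz} therefore defines smooth positive functions $n$ on $Q$ and $c$ on $\T^3\times[0,2]$. The differences $n-1$ and $c-\bar c$ are $O(\eta)$ together with all their derivatives. The first and third equations of \eqref{eq:CNS} hold for $t<1$, and so does \eqref{eq:data}.

On $Q$ define
\[
K=-\frac{\partial_tc+u\cdot\nabla c-\Delta c}{n}-\kappa_0(c).
\]
We have $u\cdot\nabla c=\eta\,u\cdot\nabla\psi/\chi(c)$ and $\bar c\,'=-\kappa_0(\bar c)$. So \eqref{eq:transport} gives $\|K\|_{C^m(Q)}\le C\eta$. Moreover $K=0$ for $t\le\frac12$, and $K$ is smooth in case (a). We extend $K$ by Lemma \ref{lem:Seeley} as well.

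For small $\eta$, the derivative $\partial_tc$ is bounded above by a negative constant. Also $c=\bar c$ for $t\le\frac12$ and for $t\ge\frac32$. Thus
\[
\Psi(x,t)=(x,c(x,t))
\]
is a diffeomorphism from $\T^3\times[0,2]$ onto $\T^3\times[\bar c(2),c_0]$, and the derivatives of its inverse are bounded uniformly in $\eta$. Set
\[
\kappa=\kappa_0+K\circ\Psi^{-1}\quad\text{on }\T^3\times[\bar c(2),c_0],\qquad\kappa=\kappa_0\quad\text{elsewhere}.
\]
The difference $\kappa-\kappa_0$ is supported in $\T^3\times[\bar c(\frac32),\bar c(\frac12)]$ and satisfies $\|\kappa-\kappa_0\|_{C^m}\le C/g$. It is smooth in case (a). For large $g$, $\kappa$ is positive for $c>0$. By the definition of $K$,
\[
\partial_tc+u\cdot\nabla c-\Delta c=-\kappa(x,c)\,n\qquad\text{on }\T^3\times[0,1).
\]
So $(n,c,u)$ solves \eqref{eq:CNS}.

It is the only smooth periodic solution with these data. Indeed, let $(\tilde n,\tilde c,\tilde u)$ be the difference of two such solutions on $[0,T]$, $T<1$. In the $L^2$ estimate for $\tilde n$, the term $\|\nabla\tilde c\|_{L^2}^2$ is absorbed by a large multiple $C_1$ of the dissipation of $\tilde c$. Gronwall's inequality then applies to $\|\tilde n\|_{L^2}^2+C_1\|\tilde c\|_{L^2}^2+\|\tilde u\|_{L^2}^2$.

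Since $u-U\in C^\infty(Q)$, the velocity is smooth on $Q\setminus\{z_*\}$ and unbounded near $z_*$. This is (i). Property (ii) follows from the energy identity, because the force $\gamma\theta e_3$ is bounded. Property (iii) was shown above. \qed

\section{Appendix}

\begin{lemma}[See \cite{OA}, Theorems 1.1 and 3.1 and Sections 9--10]\label{lem:OA}
There are smooth $U$, $\Pi$ on $\R^3\times[0,1)$, supported in a fixed compact set and vanishing near $t=0$, and $f\in C_c^\infty(\R^3\times(0,\infty))$, which solve \eqref{eq:U} and have the following properties:

(i) $U$ is unbounded as $t\uparrow1$, and extends smoothly to $t=1$ away from $x=0$;

(ii) $f$ vanishes to infinite order at $(0,1)$;

(iii) each derivative of $U$ is $O((|x|+1-t)^{-N})$ for some $N$.
\end{lemma}

Property (i) is also recorded in the introduction of \cite{CIV}, and (ii) in \cite[Theorem 1.1]{LR2}. Property (iii) is not part of the statement of \cite[Theorem 1.1]{OA}. It comes from the estimates by which the solution is constructed there. These use a concentration scale $q\simeq1-t+|x_3|^{1/D}$, where $0<D<\frac12$. In a region $|x_h|^2\le Cq$ they bound each derivative by a power of $q$. Outside this region, near the singular point, the velocity is an explicit swirl whose derivatives are bounded by powers of $|x_h|$. Since $d^{1/D}\le Cq$ in the first region and $d^{1/D}\le C|x_h|^2$ in the second, these are bounds by powers of $d$.

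Extend $U$ by zero to negative times. For large $\lambda$, the field $\lambda U(\lambda x,1-\lambda^2(1-t))$ and its pressure are supported in $\{|x|<1\}$. Its periodic extension is an unbounded admissible flow.

\begin{lemma}[Borel, see the proof of \cite{Hor}, Theorem 1.2.6]\label{lem:Borel}
Let $\mathcal B_j$, $j\ge0$, be bounded subsets of $C^\infty(\T^3)$, and let $\zeta_0\in C_c^\infty(\R)$ equal $1$ near $0$. There are $\epsilon_j>0$ such that for all choices of $a_j\in\mathcal B_j$ the series
\[
\sum_{j\ge0}a_j(x)\,(t-1)^j\,\zeta_0\big((t-1)/\epsilon_j\big)
\]
converges in $C^\infty(Q)$. Its sum lies in a fixed bounded set and has Taylor coefficients $a_j$ at $t=1$.
\end{lemma}

\begin{lemma}[See \cite{See}]\label{lem:Seeley}
There is a linear extension operator from functions on $Q$ to functions on $\T^3\times[0,2]$ vanishing for $t\ge\frac32$, which is bounded on $C^m$ for every $m$.
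\end{lemma}

\end{document}
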